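\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title[A three-dimensional nonlinear Roth theorem]{Quasipolynomial bounds in a three-dimensional nonlinear Roth theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a subset of $\{1,\dots,N\}^3$ with no nontrivial configuration $x$, $x+ye_1$, $x+y^2e_2$, $x+y^3e_3$ has density $O(\exp(-(\log N)^c))$. The same holds for any three distinct powers. This strengthens the nonlinear Roth theorem of Peluse and Prendiville, and in three dimensions it improves on a polylogarithmic bound. The main new ingredients are an extremal argument which places part of the set in a sparse complex with controlled subcomplex counts, and a method for transferring trilinear smoothing estimates to such a complex.
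\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL} came with no bounds. The first bound for a progression involving two different degrees is due to Peluse and Prendiville \cite{PP}. They showed that a subset of $[N]$ lacking
\begin{equation}\label{roth}
x,\ x+y,\ x+y^2\qquad(y\neq0)
\end{equation}
has density $O((\log\log N)^{-c})$, and later improved this to $O((\log N)^{-c})$ \cite{PP2}.

One obtains a stronger statement by letting each shift act on its own coordinate. In this form the theorem was proved, with a polylogarithmic bound, by Peluse, Prendiville and Shao \cite{PPS}. Guo, Miao and Zhan \cite{GMZ} extended their result to distinct monomials in any dimension. Meanwhile quasipolynomial bounds have been found for three-term arithmetic progressions \cite{KM}, for corners \cite{JLLOS} and for square differences \cite{GS}. We obtain a bound of this quality for three nonlinearly related shifts acting on three independent coordinates.

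\begin{theorem}\label{main}
Let $k_1<k_2<k_3$ be positive integers. There is $c=c(k_1,k_2,k_3)>0$ such that if $A\subset[N]^3$ contains no configuration
\begin{equation}\label{config}
x,\ x+y^{k_1}e_1,\ x+y^{k_2}e_2,\ x+y^{k_3}e_3\qquad(y\geq1),
\end{equation}
then $|A|\ll N^3\exp(-(\log N)^c)$.
\end{theorem}

In one dimension, the independence of the coordinates amounts to uniformity in the coefficients.

\begin{corollary}\label{cor}
Let $v_1,v_2,v_3$ be integers of absolute value at most $N^{1/2}$. If $A\subset[N]$ contains no progression $x$, $x+v_1y$, $x+v_2y^2$, $x+v_3y^3$ with $y\ge1$, then $|A|\ll N\exp(-(\log N)^c)$, with absolute constants.
\end{corollary}

Indeed, for some $x\in[-3N,4N]$ the set $\{n\in[N^{1/2}]^3:x+n\cdot v\in A\}$ has density at least $|A|/(8N)$, and it lacks \eqref{config} with exponents $1,2,3$. The choice $v=(1,1,0)$ gives \eqref{roth}. Since our saving exceeds every power of $\log N$, Theorem \ref{main} also finds \eqref{config} in every set of triples of primes with positive relative upper density.

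\begin{remark}
One would hope for a power saving, and for a result in every dimension. We prove neither. A power saving has recently been announced for square differences \cite{OAI}. Our exponent $c$ is small, and we have not tried to optimise it. The restriction to three dimensions is essential to the proofs of Lemmas \ref{triangles} and \ref{three}.
\end{remark}

The only deep input is the multilinear Weyl inequality of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, a descendant of the inverse theorem in \cite{PP}. For a set of density $e^{-L}$ it disposes of all frequencies except those near rationals of denominator $e^{O(L)}$. To restrict $y$ to multiples of all these denominators one needs $\log N\geq e^{CL}$, which gives only a polylogarithmic bound. We remove just the primes up to $L^{O(1)}$ in this way, and prove that the other denominators contribute little \emph{relative to the density of the set}.

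In \S\ref{deduction} we deduce Theorem \ref{main} from a regularisation lemma and a relative smoothing estimate. The first is proved in \S\ref{regsec}. The second is proved in \S\ref{smoothsec}, using a large sieve inequality from \S\ref{sievesec} and the transference lemmas of \S\ref{transsec}. The appendix contains three inequalities for weighted graphs.

\subsection{Notation}
\subsubsection{Standard conventions}
We write $[N]=\{1,\dots,\lfloor N\rfloor\}$ and $e(t)=e^{2\pi it}$. The symbol $\E$ denotes an average over a finite set, or the mean of a periodic function. Norms of periodic functions are taken with respect to this mean. All Hilbert spaces are finite-dimensional.

\subsubsection{Local conventions}
We fix $k_1,k_2,k_3$, and a small $\eta>0$ which depends only on them and is chosen in \S\ref{smoothsec}. Implied constants may depend on these. In \S\S\ref{sievesec}--\ref{smoothsec}, constants $c>0$ and $O(\cdot)$ \emph{in exponents} do not depend on $\eta$. The integer $L$ is large, $o(1)$ refers to $L\to\infty$, and
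\[
P:=L^{1/\eta},\qquad W:=\prod_{p\le P}p^{L^{12}},\qquad H_i:=\exp(L^{8+i})\quad(i=1,2,3).
\]
A positive integer is \emph{rough} if it has no prime factor $p\le P$. A \emph{polynomial of height $H$} is a sum $\sum_\xi a_\xi e(\xi t)$ over $\xi\in\mathbb{Q}/\Z$ whose denominators are rough and at most $H$. When $H\geq P$ is given, $U\lesssim V$ means $U\ll H^{O(\eta)}V$. A rough integer $d\le H$ has at most $\log H/\log P$ prime factors, counted with multiplicity. So $\lesssim$ absorbs a loss of $L^{O(1)}$ for each of them.

Let $X=X_1\times X_2\times X_3$, where $X_i=[Y^{k_i}]$ and $Y$ is a power of $W$. A progression in $X_i$ is \emph{$D$-admissible} if its step is at most $D$ and its length is at least $|X_i|/D$. Cut $X_i$ into $W^{k_i}$ equal intervals, and each interval into classes modulo $W^{k_i}$. The resulting progressions are the \emph{cells} of $X_i$. An \emph{$i$-line} is obtained by fixing the two coordinates other than $x_i$.

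A \emph{weighted triad} consists of functions $\nu_J\ge0$ on $\prod_{i\in J}X_i$, one for each nonempty $J\subset\{1,2,3\}$. We put
\[
g_i:=\prod_{J\ni i}\nu_J,\qquad \omega_i:=\prod_{J\not\ni i}\nu_J,\qquad \nu:=\omega_ig_i .
\]
Thus $\omega_i$ is a weight on the $i$-lines. A \emph{complex} $\cK$ is a finite simplicial complex whose vertices have types in $\{1,2,3\}$, with distinct types in each face. Given a point $x_v\in X_i$ for each vertex $v$ of type $i$, let $\nu_\cK$ be the product of the corresponding weights over all faces, including vertices.

\subsection{An outline of our argument}
\subsubsection{Regularisation}
We maximise a single functional over all subgrids and all tripartite graphs in them. At the maximum, a normalised piece of $A$ is a weighted triad for which all the averages $\E\nu_\cK$ are bounded, even within residue classes. That the triad has mass $\gg1$ follows from the argument of Kelley and Meka \cite{KM}, in the form given by Kelley, Lovett and Meka \cite{KLM}.

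\subsubsection{The Fourier mass of a line}
Most lines of the triad are not concentrated in any residue class. Their Fourier mass at rough denominators up to $H$ is then $H^{O(\eta)}$. This is a crude version of the arithmetic level-$d$ inequality of Green and Sawhney \cite{GS}, which rests on global hypercontractivity \cite{KLLM}. We include a proof.

\subsubsection{Transference}
It remains to gain $H^{-c}$ from the interaction of the three lines through a point. The Weyl inequality gives such a gain on average over $X$, but this says nothing about the sparse support of $\nu$. For two lines we transfer the gain by interpolating Schatten norms. For three lines we first use dual functions to replace each line function by a product of functions of single vertices, in the spirit of the densification of Conlon, Fox and Zhao \cite{CFZ}. Neither step requires $\nu$ to be close to a constant in any norm.

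\section{Deduction of the main theorem}\label{deduction}

We use the following case of the multilinear Weyl inequality \cite[\S6]{KMPWW}.

\begin{theorem}[Kosz--Mirek--Peluse--Wan--Wright]\label{weyl}
Let $a_1,\dots,a_m$ be distinct positive integers, and let $1<p_i<\infty$ with $\sum 1/p_i=1$. There is $c>0$ with the following property. Let $M,R\ge1$ and $f_i\in\ell^{p_i}(\Z^m)$. Suppose that some $f_j$ lies in $\ell^2$, and that its Fourier transform in the $j$th variable vanishes within $RM^{-a_j}$ of every rational of denominator at most $R$. Then
\[
\sum_{x\in\Z^m}\Bigl|\E_{M/2<y\le M}\prod_{i}f_i(x+y^{a_i}e_i)\Bigr|\ll(R^{-c}+M^{-c})\prod_i\|f_i\|_{\ell^{p_i}}.
\]
\end{theorem}

\begin{lemma}[Regularisation]\label{reg}
Fix $\delta>0$ and let $L$ be large. Suppose that $\log N\ge L^{1/\eta+23}$, and that $A\subset[N]^3$ lacks \eqref{config} and has density at least $e^{-L}$. Then there is a weighted triad, with $Y\ge W^{L}$, such that:
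\begin{enumerate}[\upshape(i)]
\item each $\nu_J\le e^{L^8}$, and the support of $\nu$ lacks \eqref{config};
\item $\E_X\nu\gg1$;
\item $\E\nu_\cK\ll_\cK1$ for every fixed complex $\cK$, when the $x_v$ range independently over any $W^{3k_3}$-admissible progressions;
\item $\E_X\omega_i|\bar g_i-m_i|^2\le\delta^4$, where $\bar g_i(x)$ and $m_i(x)$ are the averages of $g_i$ in the $i$th variable, over the cell of $x_i$ and over $X_i$ respectively.
\end{enumerate}
The implied constants do not depend on $\delta$.
\end{lemma}

Fix such a triad. Let $I$ be a cell of $X_i$, and let $g:I\to[0,e^{4L^8}]$ be the restriction of $g_i$ to this cell on some $i$-line. We call $g$, or the pair consisting of the line and the cell, \emph{flat} if
\[
d\,\E_{n\in I}\,g(n)1_{n\equiv a\ (d)}\le Ld^{\eta}\qquad\text{for all $a$ and all rough }d\le e^{L^{12}}.
\]
Apply (iii) to $s=\lceil3/\eta\rceil$ triangles sharing an edge. For each cell, the lines that are not flat have $\omega_i$-measure
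\begin{equation}\label{nonflat}
\ll\sum_{d}d\,(Ld^\eta)^{-s}=o(1).
\end{equation}
Let $\nu^\flat$ be the restriction of $\nu$ to those $x$ whose three lines are flat on the cells containing $x_1,x_2,x_3$.

With $c_d$ denoting the Ramanujan sum, put
\[
g_{(d)}(t):=\E_{n\in I}\,g(n)c_d(t-n).
\]
This is the part of $g$ with frequencies of exact denominator $d$. Define $F_{i,I}:=\sum g_{(d)}$, summed over rough $d\le H_i$, if $g$ is flat, and $F_{i,I}:=0$ otherwise. This polynomial depends on the line, which we always take to be the $i$-line through $x$.

\begin{lemma}[Relative smoothing]\label{smooth}
For any products of cells $Q=Q_1\times Q_2\times Q_3$ and $I=I_1\times I_2\times I_3$ we have, uniformly,
\[
\E_{x\in Q}\,\nu^\flat(x)\Bigl|\E_z\prod_iF_{i,I_i}(x_i+z^{k_i})-\prod_i\E F_{i,I_i}\Bigr|=o(1).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} given Lemmas \ref{reg} and \ref{smooth}]
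It suffices to derive a contradiction from Lemma \ref{reg} when $\delta$ is a small constant. Below, $y$ ranges over $(\delta Y/2,\delta Y]$. Let $g_i^\flat$ equal $g_i$ on flat pairs and zero elsewhere. Let $g_i^*$ equal $F_{i,I}$ on each cell $I$ of each $i$-line. Both vanish outside $X$. By (i), the product $\nu(x)\prod_ig^\flat_i(x+y^{k_i}e_i)$ is identically zero.

We first replace $g_i^\flat$ by $g_i^*$. Distinct frequencies of height $H_3$ are orthogonal on a cell up to $O(W^{-2})$. Hence $|g_i^*|\le H_i^2e^{4L^8}$ and $\E_X|g_i^*|^2\ll e^{8L^8}$. A rational $\xi$ of denominator at most $H_i$ is the sum of one whose denominator divides $W$ and one of height $H_i$. So $f:=g_i^\flat-g_i^*$ has correlation $O(1/W)$ with $e(\xi t)$ on every cell. If $|\beta|\le H_i(\delta Y)^{-k_i}$, then $e(\beta t)$ varies by $O_\delta(H_i/W)$ on a cell.

The Fourier transform of $f$ on each line is therefore at most $|X_i|W^{-3/4}$ on the major arcs of Theorem \ref{weyl} with $R=H_i$. These arcs have measure $O_\delta(H_i^3/|X_i|)$, so the projection of $f$ onto them has $\ell^2$ norm at most $W^{-1/2}|X|^{1/2}$. We treat this projection by H\"older's inequality and the rest of $f$ by Theorem \ref{weyl}, with exponent $2$ for $f$ and $4$ for the other two functions. Doing so for $i=1,2,3$ in turn gives
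\begin{equation}\label{minor}
\E_{x\in X}\nu^\flat(x)\Bigl|\E_y\prod_ig_i^*(x+y^{k_i}e_i)\Bigr|\ll e^{O(L^8)}\sum_iH_i^{-c}\prod_{j<i}H_j^2=o(1).
\end{equation}

Let $\varpi_x(I)$ be the proportion of $y$ for which $x_i+y^{k_i}\in I_i$ for all $i$. For fixed $x$, the range of $y$ splits into $W^{O(1)}$ progressions of step $W^{k_3}$ on which these three cells are constant. The inner average in \eqref{minor} is thus
\[
\sum_I\varpi_x(I)\,\E_z\prod_iF_{i,I_i}(x_i+z^{k_i})+O(1/W).
\]
A translate of a cell meets at most two cells, so $\sum_I\max_{x\in Q}\varpi_x(I)\le8$ for each $Q$. Lemma \ref{smooth} now yields
\begin{equation}\label{mainterm}
\E_{x\in X}\nu^\flat(x)\sum_I\varpi_x(I)\prod_i\E F_{i,I_i}=o(1).
\end{equation}

All terms here are nonnegative. Weight the pairs $(x,y)$ by $\nu(x)$. By (iii), those with some $x_i+y^{k_i}\notin X_i$ have mass $O(\delta)$, as do those with some $m_i(x)\le\delta$. Call a line and a cell a \emph{bad} pair if they are not flat, or if $|\bar g_i-m_i|>\delta/2$ there. Bad pairs have $\omega_i$-measure $O(\delta^2)$, by (iv) and \eqref{nonflat}. For fixed $y$, the points $x$ such that $x$ or $x+y^{k_i}e_i$ lies in a bad pair are covered by a union $E$ of pairs, again of measure $O(\delta^2)$. By Cauchy--Schwarz and (iii),
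\[
\E\nu1_E=\E\omega_i\bar g_i1_E\ll\delta.
\]
For small $\delta$, (ii) shows that the remaining $(x,y)$ have mass $\gg1$. For these, $\nu^\flat(x)=\nu(x)$ and each $\E F_{i,I_i}\ge\delta/2$. This contradicts \eqref{mainterm}.
\end{proof}

\section{Regularisation}\label{regsec}

In this section we prove Lemma \ref{reg}. Put
\[
\theta=10^{-4},\qquad w=L^{-1},\qquad\eps=L^{-5},\qquad D=W^L,\qquad\kappa=\frac{w\eps}{10\log D}.
\]
A \emph{grid} of step $q$ and size $Y$ is a translate of $\prod_iq^{k_i}\cdot[Y^{k_i}]$. Rescaling a grid to $X$ preserves the absence of \eqref{config}.

A \emph{triad} in a grid consists of subsets $B_i$ of its three sides and graphs $B_{ij}\subset B_i\times B_j$. Write
\[
B=B_1\times B_2\times B_3,\qquad C_{ij}=\{x\in B:(x_i,x_j)\in B_{ij}\},\qquad T=C_{12}\cap C_{13}\cap C_{23}.
\]
Let $a,t,c_{ij},b$ be the densities of $A\cap T$, $T$, $C_{ij}$, $B$ in the grid, and let $m=b^{1-3\theta}(c_{12}c_{13}c_{23})^\theta$. Among all grids whose size is a power of $W$ at most $Y_0=W^{L^{10}}$, and all triads in them with $a>0$, choose one maximising
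\begin{equation}\label{functional}
(a/t)\,(t/m)^{w}\,m^{w\eps}\,(Y/Y_0)^{\kappa}.
\end{equation}

Each of the four factors is at most $1$. Since $Y_0^{k_3}\le N$, the complete triad in some grid of size $Y_0$ shows that the maximum is at least $e^{-2L}$. Note that $t/m\le(t/b)^{1-3\theta}$. Writing $\gamma_{ij}:=c_{ij}/b\ge t/b$, we obtain
\begin{equation}\label{sizes}
a/t\ge e^{-2L},\qquad\gamma_{ij}\ge e^{-3L^2},\qquad b\ge e^{-2L^7},\qquad Y\ge W^{L^9}.
\end{equation}

Rescale the grid to $X$. Let $\mu,\tau,\sigma_{ij},\pi,\lambda$ be the uniform probability measures on $A\cap T$, $T$, $C_{ij}$, $B$, $X$. Define a signed measure of mass one by
\[
\rho:=\bigl(\mu-(1-w)\tau\bigr)/w .
\]
We use the same letters for the marginals of these measures. For a triad with $B_i'\subset B_i$ and $B'_{ij}\subset B_{ij}$, put
\[
m':=\pi(B')^{1-3\theta}\prod_{i<j}\sigma_{ij}(C'_{ij})^\theta .
\]
In this section $Q=Q_1\times Q_2\times Q_3$ denotes a product of $D$-admissible progressions.

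\begin{lemma}[Consequence of maximality]\label{extremal}
Every such subtriad satisfies $\rho(T')\le(m')^{1-\eps}$. If $B'\subset Q$, then
\begin{equation}\label{local}
\mu(T')\le\tau(T')^{1-w}Z^w\quad\text{and}\quad\rho(T')\le Z,\qquad\text{where }Z=(m')^{1-\eps}(16\lambda(Q))^{\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Maximality gives $\mu(T')\le\tau(T')^{1-w}(m')^{w(1-\eps)}$, and the first claim follows from the AM--GM inequality.

For the second, let $q\le D^3$ be the product of the steps of the $Q_i$. Split $Q_i$ into classes modulo $q^{k_i}$. We can then cover $Q$ by disjoint grids $G$ of step $q$ and size $Y/D^5$, of total cardinality at most $8|Q|$. Since $D^{5\kappa}\le2^{w\eps}$, maximality applied in $G$ gives
\[
\mu(T'\cap G)\le\tau(T'\cap G)^{1-w}(m'_G)^{w(1-\eps)}(2|G|/|X|)^{w\eps},
\]
where $m'_G$ refers to the restriction of the subtriad to $G$. Sum over $G$ by H\"older's inequality, and then apply AM--GM again.
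\end{proof}

\begin{lemma}[Spreadness]\label{spread}
Let $E\subset B_i\times B_j$ and $U_i\subset B_i\cap Q_i$, and write $\phi(U_i)=\pi(U_i)^{1-2\eps}(128\lambda(Q_i))^{2\eps}$. Then:
\begin{enumerate}[\upshape(a)]
\item $\frac\theta2\sigma_{ij}(E)\le\rho(E)\le\sigma_{ij}(E)^{\theta/2}$;
\item $\rho(U_i)\ge(1-4\theta)\pi(U_i)$ and $\pi(U_i)\le128\lambda(Q_i)$;
\item $\rho(U_i\times U_j)\le1.004\,\phi(U_i)\phi(U_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Deleting $E$ from $B_{ij}$ gives
\[
1-\rho(E)\le(1-\sigma_{ij}(E))^{\theta(1-\eps)}\le1-\tfrac\theta2\sigma_{ij}(E).
\]
Retaining only $E$ gives the other half of (a).

Let $\bar m=(1-3\theta)\pi(U_i)+\theta\sum_{j<l}\sigma_{jl}(U_i)$. By AM--GM, deleting $U_i$ from $B_i$ leaves $m'\le1-\bar m$, and retaining only $U_i$ leaves $m'\le\bar m$. Hence
\[
(1-\eps)\bar m\le\rho(U_i)\le\bar m^{1-\eps}(16\lambda(Q_i))^\eps.
\]
This forces $\bar m\le64\lambda(Q_i)$, and (b) follows.

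Let $\Gamma\ge1/4$ be the best constant in (c), over all choices of indices, sets and progressions. Suppose it is attained at $U_1\times U_2$, and consider the triad induced on $U_1\times U_2\times B_3$. We have $\phi(B_3)\le2$ and $\pi(U_i)\le\phi(U_i)$. So (a) shows that each of the three numbers $\sigma_{ij}(C'_{ij})$ is at most $4\theta^{-1}\Gamma\phi(U_1)\phi(U_2)$. Put $\Lambda=\prod_{i=1,2}128\lambda(Q_i)/\pi(U_i)\ge1$. Then \eqref{local} gives
\[
\rho(U_1\times U_2)\le(4\Gamma/\theta)^{3\theta}\pi(U_1)\pi(U_2)\Lambda^{(1+6\theta)\eps}\le(4\Gamma/\theta)^{3\theta}\phi(U_1)\phi(U_2).
\]
Thus $\Gamma\le(4\Gamma/\theta)^{3\theta}$, which implies $\Gamma\le1.004$.
\end{proof}

\begin{lemma}[Counting triangles]\label{triangles}
We have $t/b\gg\gamma_{12}\gamma_{13}\gamma_{23}$.
\end{lemma}

\begin{proof}
All averages in this proof are with respect to $\pi$. By (a), the marginal of $\rho$ on $B_i\times B_j$ has a nonnegative density supported on $B_{ij}$. Set this density to zero wherever it exceeds $\theta^{-4/\theta}/\gamma_{ij}$, and call the result $f_{ij}$. By Markov's inequality and (a), the mass lost is at most $\theta^2$.

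For $i=1,2$ let $B_i^*=\{x_i:\E_{x_3}f_{i3}\ge1-5\theta\}$. By (b), $\pi(B_i^*)\ge1-\theta$ and hence $\rho(B^*_i)\ge1-5\theta$. So $f_{12}$ has mass at least $1/2$ on $B_1^*\times B_2^*$.

Let $F_i=f_{i3}/\E_{x_3}f_{i3}$ when $x_i\in B_i^*$, and $F_i=1$ otherwise. By (c) and \eqref{sizes}, these functions satisfy the hypotheses of Lemma \ref{klm} with $\Lambda=e^{4L^2}$ and $r=10L^2$. Therefore $\E_{x_3}F_1F_2\ge1/2$ outside a set of pairs $(x_1,x_2)$ of measure $2^{-r}$. As $f_{12}\le e^{4L^2}$, this set has $f_{12}$-mass $o(1)$. Hence $\E f_{12}f_{13}f_{23}\gg1$. The lemma follows because $f_{ij}\ll1_{B_{ij}}/\gamma_{ij}$.
\end{proof}

Define
\[
\nu_i=\frac{|X_i|}{|B_i|}1_{B_i},\qquad\nu_{ij}=\frac{1_{B_{ij}}}{\gamma_{ij}},\qquad\nu_{123}=\frac ta1_A .
\]
Properties (i) and (ii) of Lemma \ref{reg} hold by \eqref{sizes} and Lemma \ref{triangles}.

\begin{lemma}[Counting complexes]\label{complexes}
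Property \textup{(iii)} holds for all $D$-admissible progressions.
\end{lemma}

\begin{proof}
We induct on the number of faces. Complexes without edges are covered by (b).

Let $G$ denote a product of nonnegative functions of single coordinates. If these are indicator functions, then (a) and (c) give
\[
\E_{Q_i\times Q_j}\nu_{ij}\nu_i\nu_jG\ll(\E_{Q_i\times Q_j}\nu_i\nu_jG)^{1-2\eps}.
\]
By decomposition into level sets and concavity, the same holds for $[0,1]$-valued functions. If instead the functions are bounded by $e^{O(L^2)}$, rescaling costs only $e^{O(\eps L^2)}\ll1$. The left side is then $\ll\E\nu_i\nu_jG+1$.

Suppose that $\cK$ has an edge but no two-dimensional face. Apply the last bound to this edge with all other vertices fixed, taking $G$ to be the product of the weights of the adjacent edges. This bounds $\E\nu_\cK$ by the counts of two smaller complexes.

In particular $\nu^-:=\prod_{|J|\le2}\nu_J$ has mean $\mathfrak m\ll1$. The functions $\nu$ and $\nu^-$ are $\mathfrak m$ times the densities of $\mu$ and $\tau$. Also Lemma \ref{spread} gives $m'\ll\lambda(Q)(\pi(B')/\lambda(Q))^{1-2\eps}$ when $B'\subset Q$. Let $F$ denote a product of nonnegative functions of pairs of coordinates. From \eqref{local} we obtain
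\[
\E_Q\nu FG\ll(\E_Q\nu^-FG)^{1-w}(\E_Q\nu_1\nu_2\nu_3G)^{w(1-3\eps)},
\]
first for indicator functions and then for $[0,1]$-valued ones. Rescaling again costs $O(1)$ if the factors of $F$ are at most $e^{O(L)}$ and those of $G$ are at most $e^{O(L^2)}$. In that case
\[
\E_Q\nu FG\ll\E_Q\nu^-FG+\E_Q\nu_1\nu_2\nu_3G+1.
\]
Apply this to a two-dimensional face of $\cK$. Among the faces not contained in it, $F$ collects those meeting it in an edge and $G$ those meeting it in a single vertex. After averaging over the other vertices, the three terms count the complexes obtained by deleting the face, its edges and its vertices respectively.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
It remains to arrange (iv). Partition $X$ into grids of step $W^j$ and size $Y/W^{2j}$. Let $g_i^{(j)}$ be the average of $g_i$, in the $i$th variable, over the sides of these grids. The partitions are nested. By Lemma \ref{complexes}, $\E\omega_i|g_i^{(j)}|^2\ll1$ for $j\le L/(2k_3)$. By Pythagoras, for any $\delta'>0$ there is $j\ll1/\delta'$ with
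\[
\sum_i\E\omega_i|g_i^{(j+1)}-g_i^{(j)}|^2\le\delta'.
\]
The mean of $\nu$ is $\gg1$ on $X$, and $\ll1$ on each grid of level $j$. So if $\delta'$ is a small multiple of $\delta^4$, there is such a grid on which $\nu$ has mean $\gg1$ and the displayed sum is at most $\delta^4$. Restrict the weights to this grid and rescale. Its $W^{3k_3}$-admissible progressions come from $D$-admissible ones, so (iii) is retained.
\end{proof}

\section{A large sieve for flat functions}\label{sievesec}

Let $P\le H\le e^{L^{12}}$. We regard a polynomial of height $H$ as a function of independent variables $t_p\in\Z_p$. Write $G=\sum_SG_S$, where $G_S$ collects the frequencies whose denominator has $S$ as its set of prime factors.

\begin{lemma}[High moments]\label{moments}
Let $G$ be a polynomial of height $H$ with values in a Hilbert space. Suppose that, for every finite set $T$ of primes and all values of $(t_p)_{p\in T}$,
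\[
\sum_{S\supset T}\E\bigl(\|G_S\|^2\bigm|(t_p)_{p\in T}\bigr)\le\Gamma^2 .
\]
Then $\|G\|_r\lesssim\Gamma$ for $r=2L^9$. The same holds for the $L^r$ norm over any progression of length at least $H^{3r}$ whose step is coprime to the denominators of $G$.
\end{lemma}

\begin{proof}
We may assume that all the sets $S$ have the same size $j\le\log H/\log P$. Expand $\E\langle G,G\rangle^{r/2}$. A term indexed by $S_1,\dots,S_r$ vanishes if some prime lies in exactly one $S_l$. Otherwise it is at most $\E\prod_l\|G_{S_l}\|$.

List each $S_l$ in increasing order. There are at most $(rj)^{rj}$ patterns of coincidences among the listed primes. For a fixed pattern, the sum of the terms is at most an integral of a product of $r$ nonnegative functions. The variables are pairs $(p,t_p)$, with counting measure in $p$, and each variable occurs in at least two factors. Each factor has $L^2$ norm at most $\Gamma$ in any subset of its variables, whatever the values of the others.

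Take the last factor, and integrate over those of its variables which occur in exactly one other factor. By Cauchy--Schwarz, this replaces the last factor by $\Gamma$, and each other factor by its $L^2$ norm in these variables. The two properties above persist, so by induction the integral is at most $\Gamma^r$. Hence $\|G\|_r\le(rj)^j\Gamma\lesssim\Gamma$.

Finally, $\|G\|^r$ has height $H^r$, and the absolute values of its coefficients sum to at most $(H\Gamma)^r$. So its average over the progression differs from its mean by $O(\Gamma^r)$.
\end{proof}

\begin{lemma}[Large sieve]\label{sieve}
Let $g$ be flat on a cell $I$. For every rough $b$ and every $a$,
\begin{equation}\label{level}
\sum_{d}\ \E_{t\equiv a\ (b)}|g_{(bd)}(t)|^2\lesssim1,
\end{equation}
where the sum is over rough $d\le H/b$ coprime to $b$. If $H^2\le e^{L^{12}}$, then every Hilbert space valued polynomial $G$ of height $H$ satisfies
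\begin{equation}\label{LS}
\E_{t\in I}\,g(t)\|G(t)\|^2\lesssim\|G\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
For rough $q\le H$ let $g^{q,a}=qg1_{a+q\Z}$. Put $\Sigma^{q,a}=\sum_dg^{q,a}_{(d)}$, summed over rough $d\le H/q$ coprime to $q$. Let $\Theta$ be the largest of the norms $\|\Sigma^{q,a}\|_2$.

We have $c_{bd}=c_bc_d$ for coprime $b$ and $d$. Also $c_b(n)$ is a signed sum of $\lesssim1$ of the functions $b'1_{b'\mid n}$ with $b'\mid b$. So once $t$ is fixed modulo $b$, the function $g^{q,a}_{(bd)}$ is a signed sum of functions $g^{qb',a'}_{(d)}$. The signs and classes do not depend on $d$. Therefore, for $b$ coprime to $q$,
\begin{equation}\label{restr}
\sum_{d\le H/(qb),\ (d,qb)=1}\E\bigl(|g^{q,a}_{(bd)}|^2\bigm|t\bmod b\bigr)\lesssim\Theta^2 .
\end{equation}
There are $\lesssim1$ rough integers $b\le H$ with a given set of prime factors. Lemma \ref{moments} thus gives $\|\Sigma^{q,a}\|_r\lesssim\Theta$, and the same bound holds over $I\cap(a+q\Z)$.

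On this progression $g$ has mean $\lesssim1$ and is at most $e^{4L^8}$. So its $L^{r'}$ norm there is $\lesssim1$, where $1/r+1/r'=1$. At the maximising pair $(q,a)$, H\"older's inequality gives
\[
\Theta^2=\E_I\,g^{q,a}\overline{\Sigma^{q,a}}\lesssim\Theta .
\]
Hence $\Theta\lesssim1$, and \eqref{restr} with $q=1$ is \eqref{level}.

For \eqref{LS}, run this argument at height $H^2$. The left side of \eqref{LS} equals $\E\,\Sigma^{1,0}\|G\|^2$, which is at most $\|\Sigma^{1,0}\|_r\|G\|_{2r'}^2$. Since $\|G\|_\infty\le H\|G\|_2$, we have $\|G\|_{2r'}\lesssim\|G\|_2$.
\end{proof}

\section{Transferring smoothing estimates to a sparse triad}\label{transsec}

Fix a product of cells $Q$ and a height $H\ge P$ with $H^2\le e^{L^{12}}$. All moduli below are rough and at most $H$. The residue classes of $Q_i$ to such a modulus have equal sizes up to a factor $2$, and (iii) applies to them. The three coordinates play symmetric roles from now on. We use the standard Gauss sum bound
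\begin{equation}\label{gauss}
\E_ze(\xi z^{k})\ll d^{-1/k}\qquad\text{when $\xi$ has denominator $d$}.
\end{equation}

\begin{lemma}[Dense smoothing]\label{dense}
Let $m\in\{2,3\}$ and let $f_1,\dots,f_m$ be functions on $(\Z/v\Z)^m$. Suppose that $f_j$ has no frequency of denominator at most $R$ in its $j$th variable. Then
\[
\E_{r}\Bigl|\E_z\prod_if_i(r+z^{k_i}e_i)\Bigr|\ll R^{-c}\|f_j\|_2\prod_{i\ne j}\|f_i\|_{2m-2}.
\]
\end{lemma}

\begin{proof}
Extend the functions periodically and restrict them to $\prod_i[2M^{k_i}]$. As $M\to\infty$, the major arcs of Theorem \ref{weyl} carry a vanishing proportion of the $\ell^2$ norm of $f_j$. Remove this part, apply the theorem, and pass to the limit.
\end{proof}

Given $x_3\in Q_3$ and $i\in\{1,2\}$, equip each residue class in $Q_i$ with the measure $\pi_i$ which has density $\nu_i\nu_{i3}$ with respect to the uniform probability measure on that class. The kernel $\varkappa=\nu_{12}\nu_{123}$ makes each pair of classes a weighted graph. Let $\Gamma(x_3)\ge1$ be least such that all these graphs are $\Gamma(x_3)$-bounded, in the sense of the appendix. By (iii), $\E\nu_3\Gamma^s\ll_sH^4$ for every fixed $s$. Taking $s$ large and using H\"older's inequality gives
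\begin{equation}\label{Gamma}
\E_{x_3\in Q_3}\nu_3(x_3)\Gamma(x_3)^{O(1)}\lesssim1 .
\end{equation}

\begin{lemma}[Two lines]\label{two}
Fix $x_3$, coprime $u,v$ with $uv\le H$, and classes $Q_1'\subset Q_1$ and $Q_2'\subset Q_2$ modulo $u$. Let $f_1$ on $Q_2'\times\Z/v\Z$ and $f_2$ on $Q_1'\times\Z/v\Z$ take values in Hilbert spaces. Suppose that, for each $x_2$, the frequencies of denominator at most $R$ carry at most a proportion $1/R$ of the norm $\|f_1(x_2,\cdot)\|_2$. Then
\[
\iint\varkappa\,\bigl\|\E_zf_1(x_2,x_1+z^{k_1})\otimes f_2(x_1,x_2+z^{k_2})\bigr\|\,d\pi_1d\pi_2\ll\Gamma(x_3)^{O(1)}R^{-c}\|f_1\|\|f_2\|,
\]
where $\|f_1\|^2=\int\|f_1(x_2,\cdot)\|_2^2\,d\pi_2$, and similarly for $f_2$.
\end{lemma}

\begin{proof}
We first note that Lemma \ref{dense} with $m=2$ extends to Hilbert space valued functions. Indeed, for independent Gaussian vectors $\zeta_1,\zeta_2$, any tensor $\Psi$ satisfies $\|\Psi\|\ll\E|\langle\Psi,\zeta_1\otimes\zeta_2\rangle|$. By Cauchy--Schwarz, the lemma also tolerates a low frequency part of relative norm $1/R$.

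For $r\in(\Z/v\Z)^2$, restrict to the classes $x_i\equiv r_i\pmod v$. Let $J_r$ be the integral in the statement over these classes, and let $J_r^0$ be the same integral without $\varkappa$. Put $A_r^2=\int\E_z\|f_1(x_2,r_1+z^{k_1})\|^2d\pi_2$, integrated over the class of $r_2$, and define $B_r$ likewise from $f_2$. Then $\E_rA_r^2\ll\|f_1\|^2$ and $\E_rB_r^2\ll\|f_2\|^2$.

For each $r_2$, choose $x_2$ in its class at random according to $\pi_2/\Gamma$. Use $f_1(x_2,\cdot)$ as the $r_2$th row of a function on $(\Z/v\Z)^2$, and use the zero row with the leftover probability. Independently build the columns of a second function from $f_2$. Applying the dense estimate and taking expectations gives
\[
\E_rJ_r^0\ll\Gamma^{O(1)}R^{-c}\|f_1\|\|f_2\|.
\]
By Lemma \ref{transfer}, $J_r\ll\Gamma^{O(1)}(J_r^0)^{1/80}(A_rB_r)^{79/80}$. H\"older's inequality in $r$ completes the proof.
\end{proof}

\begin{lemma}[A sparse Loomis--Whitney inequality]\label{LW}
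For each $i$, let $E_i$ be a set of $i$-lines with $\E_Q\omega_i1_{E_i}\le\ell\ll1$. Then $\E_Q\nu1_{E_1}1_{E_2}1_{E_3}\lesssim\ell^{21/20}$.
\end{lemma}

\begin{proof}
Put $\alpha(x_3)=\E_{x_2}\nu_2\nu_{23}1_{E_1}$ and $\beta(x_3)=\E_{x_1}\nu_1\nu_{13}1_{E_2}$. Both have $\nu_3$-weighted mean at most $\ell$. So $V_3=\{\alpha>\ell^{1/4}\}$ has $\nu_3$-measure at most $\ell^{3/4}$. By Lemma \ref{holder}, H\"older's inequality and \eqref{Gamma}, the points with $x_3\notin V_3$ contribute at most
\[
\E\nu_3\Gamma(\alpha\beta)^{3/4}1_{\alpha\le\ell^{1/4}}\le\ell^{11/80}\,\E\nu_3\Gamma\alpha^{1/5}\beta^{3/4}\lesssim\ell^{87/80}.
\]
Define $V_2$ in the same way from $E_1$ and $E_3$. It remains to treat $(x_2,x_3)\in V_2\times V_3$. The kernel $\nu_{23}\E_{x_1}g_1$ is $O(1)$-bounded by (iii). Lemma \ref{holder} therefore bounds this last contribution by $O(\ell^{9/8})$.
\end{proof}

\begin{lemma}[Three lines]\label{three}
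For each $i$, let $h_i$ assign to every $i$-line a $1$-bounded function on $\Z/u\Z$. Suppose that, for one index $j$, all frequencies of $h_j$ have the same denominator $u'\ge H^{1/10}$. Then
\[
\E_{x\in Q}\,\nu^\flat(x)\Bigl|\E_z\prod_ih_i(x_i+z^{k_i})\Bigr|\lesssim H^{-c}.
\]
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the projection onto the frequencies of denominator $u'$, and let the other $\Pi_i$ be the identity. Each $\Pi_i$ is a combination of translations whose coefficients have absolute sum $\lesssim1$.

We allow the functions to be randomised. A \emph{strategy} in direction $i$ consists of two functions of an $i$-line $\ell$ and an auxiliary variable $o_i$: a weight $\varrho_i(\ell,o_i)\ge0$ with $\E_{o_i}\varrho_i\le1$, and a $1$-bounded function $h_i(\ell,o_i,\cdot)$ on $\Z/u\Z$. The \emph{value} of three strategies is
\[
\E_{x\in Q}\nu^\flat\,\E_{o_1,o_2,o_3}\varrho_1\varrho_2\varrho_3\,|K|,\qquad K:=\E_z\prod_i\Pi_ih_i(x_i+z^{k_i}).
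\]
The given functions are strategies with no auxiliary variable. Let $\Delta$ be their value.

Call a strategy in direction $1$ \emph{split} if $o_1=(x_2',x_3')\in Q_2\times Q_3$, if $h_1=b(x_2,o_1,t)b'(x_3,o_1,t)$ with $b,b'$ both $1$-bounded, and if
\[
\varrho_1\le\varrho_1^*:=u^2\,1_{x_2'\equiv x_2,\ x_3'\equiv x_3\ (u)}\,\omega_1(x_2',x_3')\,\nu_{23}(x_2,x_3')\,\nu_{23}(x_2',x_3).
\]
Split strategies in the other directions are defined symmetrically.

\smallskip
\emph{Step 1: splitting one strategy.} Suppose that the value is $\Delta_0$ and that the first strategy has no auxiliary variable. We replace it by a split strategy so that the value remains $\gtrsim\Delta_0^{O(1)}$.

Write $\nu^\flat|K|=\nu f_0K$, where $f_0(x,o_2,o_3)$ is $1$-bounded and vanishes off the support of $\nu^\flat$. With $f_0$ and the other two strategies fixed, the value is a linear form $\E\,\omega_1\E_th_1\overline{\mathcal D}$ in $h_1$. The dual function $\mathcal D(x_2,x_3,t)$ satisfies $\Pi_1\mathcal D=\mathcal D$, and $|\mathcal D|\lesssim1$ by flatness. By Cauchy--Schwarz, the form is $\gg\Delta_0^2$ when $h_1=\mathcal D$.

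Fix $z$ and the residues $r_i$ of the $x_i$ modulo $u$. Apply Cauchy--Schwarz to duplicate $(x_2,o_3)$, which removes $h_2$. Apply it again to duplicate $(x_3,o_2)$, which removes both copies of $h_3$. In each case the variables that are not duplicated have total weight $O(1)$, by (iii). The only factor still depending on $z$ is $G(r_1+z^{k_1})$, where
\[
G(t)=\mathcal D(x_2,x_3,t)\,\overline{\mathcal D(x_2',x_3,t)\,\mathcal D(x_2,x_3',t)}\,\mathcal D(x_2',x_3',t).
\]
Average over $z$, take absolute values, and average out the auxiliary variables. One further use of Cauchy--Schwarz and (iii) removes the weights involving $x_1$. We arrive at
\[
\E_{x_2,x_3,o_1}\,\omega_1\varrho_1^*\;\E_{r_1}\bigl|\E_zG(r_1+z^{k_1})\bigr|^2\gtrsim\Delta_0^{16}.
\]

By Parseval and \eqref{gauss}, half of this comes from frequencies of denominator $\lesssim\Delta_0^{-O(1)}$. So for one such frequency $\xi$,
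\[
\E_{x_2,x_3,o_1}\,\omega_1\varrho_1^*\,|\E_tG(t)e(-\xi t)|\gtrsim\Delta_0^{O(1)}.
\]
Up to a factor $\lesssim1$, the absolute value equals $|\E_t\,bb'\overline{\mathcal D}|$, with $b$ and $b'$ of the required form. By (iii), the lines with $\E_{o_1}\varrho_1^*>\Lambda$ contribute $\lesssim1/\Lambda$. Discard them for a suitable $1\le\Lambda\lesssim\Delta_0^{-O(1)}$, and put $\varrho_1=\varrho_1^*/\Lambda$ on the remaining lines. By the definition of $\mathcal D$ and the triangle inequality, this split strategy has value $\gtrsim\Delta_0^{O(1)}$.

\smallskip
\emph{Step 2: removing the sparse weights.} Applying Step 1 in each direction gives three split strategies of value $\gtrsim\Delta^{O(1)}$. Majorise each $\varrho_i$ by $\varrho_i^*$. Fix $o=(o_1,o_2,o_3)$ and the residues $r$. Then $K$ is a combination of $1$-bounded products $a_1(x_1)a_2(x_2)a_3(x_3)$, with coefficients of absolute sum $\lesssim1$. The weight $\nu_1\nu_2\nu_3\varrho_1^*\varrho_2^*\varrho_3^*$ factors as $\prod_i\omega_i(o_i)$ times a product measure $\pi_1\times\pi_2\times\pi_3$ in $x$.

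We apply \eqref{T1} twice. The first application is between the edge $(x_1,x_2)$, with measure $\nu_{12}\,d\pi_1d\pi_2$, and the vertex $x_3$. It removes the kernel $\nu_{13}\nu_{23}\nu_{123}$. The second is between $x_1$ and $x_2$, for fixed $x_3$, and removes $\nu_{12}$.

The constants in these applications are subgraph counts depending on $r$ and $o$. Any fixed moment of such a count, against the weight $\prod_i\omega_i(o_i)$, is the count of a complex, and so is $O(1)$. H\"older's inequality therefore gives
\begin{equation}\label{nosparse}
\E_{x\in Q}\,\nu_1\nu_2\nu_3\,\E_o\,\varrho_1^*\varrho_2^*\varrho_3^*\,|K|\gtrsim\Delta^{O(1)}.
\end{equation}
By (iii) once more, we may restrict \eqref{nosparse} to those $x$ for which each $\E_{o_i}\varrho_i^*\lesssim\Delta^{-O(1)}$.

\smallskip
\emph{Step 3: sampling.} For each $i$ and each residue $r_i$, independently choose one $x_i$ in that class with probability proportional to $\nu_i$. For each $i$-line through the chosen points, independently choose $o_i$ with probability proportional to $\varrho_i^*$. When a weight vanishes identically, choose arbitrarily.

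This turns each $h_i$ into a $1$-bounded function on $(\Z/u\Z)^3$. By \eqref{nosparse}, the expected value of $\E_r|K|$ is $\gtrsim\Delta^{O(1)}$. By Lemma \ref{dense}, applied to the functions $\Pi_ih_i$, it is always $\lesssim H^{-c}$. The lemma follows.
\end{proof}

\section{The relative smoothing estimate}\label{smoothsec}

\begin{proof}[Proof of Lemma \ref{smooth}]
Write $F_{i,I_i}=\sum_dF_{i,d}$, according to the exact denominator $d$. These functions satisfy \eqref{level}. We must bound the contribution of all triples $(d_1,d_2,d_3)\ne(1,1,1)$.

\smallskip
\emph{Separating the primes.} For nonempty $J\subset\{1,2,3\}$, let $n_J$ be the part of $\operatorname{lcm}(d_1,d_2,d_3)$ composed of the primes which divide $d_i$ precisely for $i\in J$. Group the triples into blocks by fixing, for each $J$, a dyadic range $N_J\le n_J<2N_J$ and the number of distinct primes dividing $n_J$. Put $H=2^7\prod_JN_J$, so that $P\le H\le2^7H_1H_2H_3$. There are $(\log H)^{O(1)}$ blocks for each dyadic $H$. It is thus enough to prove that the sum $K(x)$ over one block satisfies
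\begin{equation}\label{goal}
\E_Q\nu^\flat|K|\lesssim H^{-c}.
\end{equation}
We then take $\eta$ small and sum over $H\ge P$.

Give each rough prime $p\le H$ an independent uniform label in $\{0,\dots,\lfloor\log H\rfloor\}^3$. Retain a triple if its vector of $p$-adic valuations equals the label of $p$ whenever $p\mid d_1d_2d_3$. All triples in the block survive with the same probability, which is $\gtrsim1$. So we may fix the labels, and prove \eqref{goal} for the retained triples.

The seven numbers $n_J$ now vary independently, use disjoint sets of primes, and determine the $d_i$. We write $u=n_{123}$, $v_{ij}=n_{ij}$ and $s_i=n_i$.

Let $\cV_{ij}=\bigoplus_{v_{ij}}L^2(\Z/v_{ij}\Z)$. For $\{i,j,l\}=\{1,2,3\}$ and $t\in\Z/u\Z$, define $G_i(u,t)\in\cV_{ij}\otimes\cV_{il}$ as follows. Evaluate $F_{i,d_i}$ at $t$ on the primes of $u$, and at $x_i+z^{k_i}$ on all other primes. Average over $z\bmod s_i$, and sum over $s_i$. What remains is a function of $v_{ij}$, $v_{il}$ and $z\bmod v_{ij}v_{il}$. Viewing these tensors as operators with the Hilbert--Schmidt norm, we have
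\begin{equation}\label{trace}
K=\sum_u\E_{z\bmod u}\operatorname{tr}(G_1G_2G_3),\qquad G_i=G_i(u,x_i+z^{k_i}).
\end{equation}

For a fixed line and fixed $(u,t)$, the tensor $G_i(u,t)$ is a polynomial of height $H$ in $x_i$. By \eqref{level}, it satisfies the hypothesis of Lemma \ref{moments} with $\Gamma\lesssim1$. Markov's inequality and a union bound over $(u,t)$ give
\begin{equation}\label{sup}
\max_{u,t}\|G_i(u,t)\|\lesssim1
\end{equation}
outside a set of $x$ of $\nu$-measure at most $H^{-100}$. We may ignore this set, since $|K|\lesssim H^3$. Next, \eqref{LS}, Parseval, \eqref{gauss} and \eqref{level} give
\begin{equation}\label{square}
\E_Q\nu^\flat\sum_u\E_z\|G_i\|^2\lesssim N_i^{-c}.
\end{equation}

Choose small constants $\delta_3$, $\delta_2$, $\delta_1$, in this order, each sufficiently small in terms of the previous ones and the $k_i$. There are three cases.

\smallskip
\emph{Case 1: some $N_i\ge H^{\delta_1}$.} Bound the trace by $\|G_1\|\|G_2\|\|G_3\|$. Apply \eqref{sup} to one index other than $i$, and Cauchy--Schwarz and \eqref{square} to the remaining two. This proves \eqref{goal}.

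Otherwise there are $H^{O(\delta_1)}$ choices for the $s_i$ and for the three frequencies with these denominators. Each choice contributes a factor of modulus at most $1$, and the corresponding Fourier coefficients of the $F_{i,d}$ still satisfy \eqref{level}. At a cost of $H^{O(\delta_1)}$, we may therefore assume from now on that all $s_i=1$.

\smallskip
\emph{Case 2: some $N_{ij}\ge H^{\delta_2}$, say $N_{12}$.} By \eqref{trace} and \eqref{sup},
\[
|K|\lesssim\sum_u\E_z\|G_1G_2\|,
\]
where the product contracts $\cV_{12}$. Let $R\ge1$. Delete the entries of $G_1$ with $\gcd(z,v_{13})>R$, and those of $G_2$ with $\gcd(z,v_{23})>R$. Such $z$ have density $\lesssim1/R$. So the proof of \eqref{square} shows that this changes the $\nu^\flat$-weighted mean by $\lesssim R^{-1/2}$.

For $k\le k_3$ and rough $v\le H$, the congruence $z^k\equiv t\pmod v$ has $\lesssim R^k$ solutions with $\gcd(z,v)\le R$. Indeed, modulo $p^e$ there are at most $kp^{(k-1)a}$ solutions with $\gcd(z,p^e)=p^a$. Hence, at a cost $\lesssim R^{k_3}$ in $\|G_1G_2\|$, we may replace $x_1+z^{k_1}\bmod v_{13}$ and $x_2+z^{k_2}\bmod v_{23}$ by free uniform variables.

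Apply the triangle inequality in $v=v_{12}$. Then fix $x_3$, $u$, $v$, and the residues of $x_1,x_2,z$ modulo $u$. What remains has the form in Lemma \ref{two}, with $f_1$ and $f_2$ taking values in $\cV_{13}$ and $\cV_{23}$. For one of these two functions, all frequencies have denominator at least $v^{1/2}$. We obtain the bound $\Gamma(x_3)^{O(1)}H^{-c\delta_2}\|f_1\|\|f_2\|$.

On averaging over the residues and summing over $u$ and $v$, each of $\|f_1\|^2$ and $\|f_2\|^2$ totals $\lesssim\Gamma(x_3)$, by \eqref{level}. Cauchy--Schwarz and \eqref{Gamma} now give
\[
\E_Q\nu^\flat|K|\lesssim R^{-1/2}+R^{k_3}H^{-c\delta_2}.
\]
A suitable choice of $R$ makes this $\lesssim H^{-c\delta_2}$, which outweighs the loss $H^{O(\delta_1)}$.

\smallskip
\emph{Case 3: all $N_{ij}<H^{\delta_2}$.} Expanding into frequencies as before, at a cost of $H^{O(\delta_2)}$, we are left with
\[
K=\sum_u\E_z\prod_if_{i,u}(x_i+z^{k_i}).
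\]
Here $u\gg H^{1/2}$. On each line, \eqref{level} gives $\|f_{i,u}\|_\infty\lesssim1$ and $\sum_u\|f_{i,u}\|_2^2\lesssim1$. Put $R=H^{\delta_3}$, and call $u$ \emph{heavy} for an $i$-line if $\|f_{i,u}\|_2>R^{-3}$.

Consider first the terms for which $u$ is not heavy for, say, the $1$-line through $x$. We bound these in absolute value. The points where $|f_{1,u}|\le1/R$ contribute $\lesssim1/R$, by Cauchy--Schwarz and \eqref{square}.

The remaining part $f'=|f_{1,u}|1_{|f_{1,u}|>1/R}$ has support of density at most $R^{-4}$. Hence $\|f'\|_1\le R^{-2}\|f'\|_2$, and the frequencies of denominator at most $R$ carry norm at most $\|f'\|_2/R$. Use $|f_{3,u}|\lesssim1$, and apply Lemma \ref{two} to $f'$ and $|f_{2,u}|$, with moduli $1$ and $u$. Summing over $u$ by Cauchy--Schwarz and using \eqref{Gamma}, we get a total of $\lesssim R^{-c}$.

Finally, consider the terms for which $u$ is heavy for all three lines. Let $\ell_u$ be the sum over $i$ of the $\omega_i$-measure of the $i$-lines for which $u$ is heavy. Then $\sum_u\ell_u\lesssim R^6$. The contribution of $u$ is $\lesssim\ell_u^{21/20}$ by Lemma \ref{LW}. It is also $\lesssim H^{-c}$ by Lemma \ref{three}, since one of the three denominators is at least $u^{1/3}$. The total is therefore
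\[
\lesssim\sum_u\min(\ell_u^{21/20},H^{-c})\le H^{-c/21}\sum_u\ell_u\lesssim R^6H^{-c/21}.
\]
For small $\delta_3$ we have shown that $\E_Q\nu^\flat|K|\lesssim H^{-c\delta_3}$. This outweighs the loss $H^{O(\delta_2)}$, and \eqref{goal} follows.
\end{proof}

\appendix
\section{Inequalities for weighted graphs}

A \emph{weighted graph} is a kernel $\varkappa\ge0$ on the product of two finite measure spaces. The \emph{count} of a bipartite graph is the integral of the product of $\varkappa$ over its edges. For $\Gamma\ge1$, we say that $\varkappa$ is \emph{$\Gamma$-bounded} if every subgraph of $K_{4,4}$, including a single vertex, has count at most $\Gamma$.

\begin{lemma}\label{holder}
If $\varkappa$ is $\Gamma$-bounded and $f,g\ge0$, then $\iint\varkappa(x,y)f(x)g(y)\le\Gamma\|f\|_{4/3}\|g\|_{4/3}$.
\end{lemma}

\begin{proof}
Apply H\"older's inequality in $y$ and expand the fourth power. Then apply it again in the four copies of $x$. This gives the bound with the sixteenth root of the count of $K_{4,4}$ in place of $\Gamma$.
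\end{proof}

\begin{lemma}[Removing a weight]\label{transfer}
Let $\varkappa$ be $\Gamma$-bounded. If $\Psi(x,y)=\langle a(x),b(y)\rangle$ for vectors of norm at most $1$, then
\begin{equation}\label{T1}
\iint\varkappa|\Psi|\le\Gamma\Bigl(\iint|\Psi|\Bigr)^{1/8}.
\end{equation}
If $\Phi(x,y)=\|\E_za(x,z)\otimes b(y,z)\|$, with $A^2=\int\E_z\|a\|^2$ and $B^2=\int\E_z\|b\|^2$, then
\[
\iint\varkappa\,\Phi\ll\Gamma^{O(1)}\Bigl(\iint\Phi\Bigr)^{1/80}(AB)^{79/80}.
\]
\end{lemma}

\begin{proof}
The kernel $|\Psi|^2=\langle a\otimes\bar a,b\otimes\bar b\rangle$ has trace norm at most $\Gamma$. The count of $K_{2,2}$ is the fourth power of the Schatten norm $\|\varkappa\|_{S_4}$. By H\"older's inequality for Schatten norms,
\[
\iint\varkappa|\Psi|^2\le\|\varkappa\|_{S_4}\bigl\||\Psi|^2\bigr\|_{S_1}^{1/2}\bigl\||\Psi|^2\bigr\|_{S_2}^{1/2}\le\Gamma^{3/4}\Bigl(\iint|\Psi|\Bigr)^{1/4}.
\]
Cauchy--Schwarz now gives \eqref{T1}.

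For the second claim, normalise so that $A=B=1$, and let $\Lambda\ge1$. By Lemma \ref{holder}, the points with $\E_z\|a\|^2>\Lambda^2$ or $\E_z\|b\|^2>\Lambda^2$ contribute $\ll\Gamma^{O(1)}\Lambda^{-1/2}$. On the remaining points, apply \eqref{T1} to
\[
\Lambda^{-4}\Phi^2=\Lambda^{-4}\E_{z,z'}\langle a(x,z),a(x,z')\rangle\langle b(y,z),b(y,z')\rangle .
\]
By Cauchy--Schwarz, they contribute at most $\Gamma\Lambda^2(\iint\Phi)^{1/16}$. Take $\Lambda=\max(1,(\iint\Phi)^{-1/40})$.
\end{proof}

The last lemma is a version of the theorem of Kelley, Lovett and Meka \cite{KLM} on products of spread matrices, and the proof follows their method.

\begin{lemma}[Products of spread kernels]\label{klm}
Let $r$ be even, and let $\Lambda\ge1$ satisfy $\Lambda^{16r\eps}\le1.005$. For $i=1,2$, let $F_i(x_i,z)\in[0,\Lambda]$ be a kernel on a product of probability spaces, with $\E_zF_i=1$. Suppose that $\E F_i1_S\le1.01(\E1_S)^{1-2\eps}$ for every rectangle $S$. Then $\|\E_zF_1F_2-1\|_r\le1/4$.
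\end{lemma}

\begin{proof}
Put $f_i=F_i-1$ and $\Delta_i(x,x')=\E_zf_i(x,z)f_i(x',z)$. We have $\E_zF_1F_2-1=\E_zf_1f_2$. Expanding the $r$th power and applying Cauchy--Schwarz gives
\[
\|\E_zf_1f_2\|_r^2\le\|\Delta_1\|_r\|\Delta_2\|_r .
\]
Every moment of $\Delta_i$ is an average of squares. Hence
\[
8^r\|\Delta_i\|_r^r\le\binom{8r}{r}\E\Delta_i^r\le\E(1+\Delta_i)^{8r}.
\]
The right side is the count of $K_{2,8r}$ in $F_i$.

By level sets and concavity, the hypothesis on rectangles extends to products of two $[0,1]$-valued functions. Apply it to one edge of a subgraph of $K_{2,8r}$, with all other vertices fixed. There are at most $8r$ adjacent edges, so rescaling their weights costs at most $\Lambda^{16r\eps}$. By H\"older's inequality, the count is then at most $1.02$ times a weighted geometric mean of two counts with fewer edges. By induction, the count of $K_{2,8r}$ is at most $1.02^{16r}$. So $\|\Delta_i\|_r\le1.02^{16}/8<1/4$.
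\end{proof}

\end{document}
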